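\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\la}{\lambda}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\vo}{\mathbf{c}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Ch}{Ch}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Uniform asymptotics of numbers of branched coverings of a torus,
with a sharp error term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Branched coverings and volumes}

Let $C=(C_1,\dots,C_s)$, $s\ge1$, be nontrivial conjugacy classes in the
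symmetric group $S(d)$.

\begin{definition}
Let $d!\,\CC_d(C)$ be the number of solutions in $S(d)$ of
$$
aba^{-1}b^{-1}c_1\cdots c_s=1\,,\qquad c_i\in C_i\,,
$$
which generate a transitive group. Thus $\CC_d(C)$ counts connected
$d$-fold coverings of a torus with monodromy $C_i$ at the $i$th of $s$
given points, weighted by the inverse order of the automorphism group.
\end{definition}

Let $M_i$ be the number of points moved by an element of $C_i$, let
$m=(m_1,\dots,m_n)$ list the lengths of the nontrivial cycles of all the
$C_i$ together, and put $M=\sum M_i=\sum m_j$. We assume that $M-n$ is
even, since otherwise there are no coverings. The genus $g$ of the
covering satisfies
$$
2g-2=M-n\,,\qquad 2g-2<M\le 4g-4\,.
$$
By the \emph{ramification type} we mean the list of the $s$ cycle types
with fixed points omitted. It defines $C$ for every $d\ge\max M_i$.

When each $C_i$ is a single cycle, write $\CC_d(m)$ for $\CC_d(C)$.
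Eskin and Okounkov \cite{EO} computed the constant in
\begin{equation}\label{EO}
\sum_{d\le X}\CC_d(m)\sim\vo(m)\,\frac{X^{M+1}}{M+1}\,,\qquad
X\to\infty\,,
\end{equation}
in terms of Bernoulli numbers. The number $\vo(m)/(M+1)$ is the volume of
the moduli space $\mathcal H_1(m_1-1,\dots,m_n-1)$ of holomorphic
differentials of unit area. We use the normalization
$$
V(m)=\tfrac12\,m_1\cdots m_n\,\vo(m)\,.
$$
Formula \eqref{EO} concerns an average over the degree, with the
ramification fixed. Our goal is a formula for each individual degree,
with the best possible error term, which holds for all ramification
types at once.

\subsection{Earlier work}

For a fixed ramification type, $\sum_d\CC_d(C)q^d$ is a quasimodular form
\cite{BO,EO}. By a standard argument this gives the asymptotics of a
single coefficient, but with an error that depends on the type.

The constants $V(m)$ have been studied closely. Eskin and Zorich
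conjectured that $V(m)\to1$ as $g\to\infty$. This was proved for simple
zeros in \cite{CMZ}, for one zero in \cite{S1}, and in general by Aggarwal
\cite{A}. Chen, M\"oller, Sauvaget and Zagier \cite{CMSZ} found a
recursion for the volumes and showed that
\begin{equation}\label{CMSZ}
V(m)=1-\zeta(2)/M+O(M^{-2})\,,
\end{equation}
and Sauvaget \cite{S2} obtained the full expansion. All these results let
$d\to\infty$ first and $g\to\infty$ afterwards. For Hurwitz numbers of
fixed degree and large genus, see \cite{ALR,Li}. For double Hurwitz
numbers of the sphere, a joint limit with $2g/d-\log d\to\infty$ is
treated in \cite{LT}.

\subsection{Summary of results}

Put $x_i=M_i/d$ and
$$
P_0=\prod_i(1-x_i)\,,\qquad P_1=\sum_i x_i\prod_{j\ne i}(1-x_j)\,.
$$
These are the probabilities that a given sheet is moved by none, or by
exactly one, of the independent random permutations $c_i\in C_i$. With
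$\sigma_k(d)=\sum_{c\mid d}c^k$, define
\begin{equation}\label{theta}
\theta=\zeta(2)\,\frac dM-P_1\sum_{e\ge1}\sigma_1(e)\,P_0^{\,e-1}\,.
\end{equation}
This number is bounded by an absolute constant and equals
$\frac12+O(M/d)$, see Lemma \ref{ltheta}. Finally, let $g_*=\min(g,d)$.

\begin{theorem}\label{main}
For every $d$ and every $C$ with $g\ge3$ we have
$$
\frac{\CC_d(C)}{2\,|C_1|\cdots|C_s|}
=V(m)\,\frac{\sigma_{1-2g}(d)}{\zeta(2g)}+\frac\theta d
+O\left(\frac{\log^K g_*}{g_*\,d}\right),
$$
where $K$ and the implied constant are absolute.
\end{theorem}

No relation is assumed between the degree, the genus, the number of
branch points and the lengths of the cycles. By \eqref{CMSZ}, the positive
numbers $V(m)$ are bounded away from zero, so we obtain:

\begin{corollary}\label{cor}
For $g\ge3$, with an absolute implied constant,
$$
\CC_d(C)=2\,V(m)\,\frac{\sigma_{1-2g}(d)}{\zeta(2g)}\;
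|C_1|\cdots|C_s|\,\left(1+O\Big(\frac1d\Big)\right).
$$
The error term is optimal: it is asymptotic to $1/2d$ whenever
$g\to\infty$ and $d/g\to\infty$.
\end{corollary}

The case $s=1$ counts square-tiled surfaces with exactly $d$ squares in
any stratum. In the setting of \eqref{EO} we have
$|C_i|=d(d-1)\cdots(d-m_i+1)/m_i$, and we find the exact range in which
the volume alone predicts the number of coverings.

\begin{corollary}
Let $d\to\infty$ and let $m$ vary arbitrarily with $d$, subject to
$g\ge3$ and $m_i\le d$. Then
$$
\CC_d(m)\sim\vo(m)\,d^M\,\frac{\sigma_{1-2g}(d)}{\zeta(2g)}
\quad\text{if and only if}\quad \sum m_i^2=o(d)\,.
$$
\end{corollary}

The proof of Theorem \ref{main} has four steps. In Section \ref{s2} we
write $\CC_d(C)$ as a signed count of fillings of diagrams, starting from
the character formula of F\'eray and \'Sniady \cite{FS}. Connectedness
appears there as a condition on the filling, so the cancellation between
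disconnected coverings is carried out exactly. In Section \ref{s3} we show
that only diagrams close to a single row matter. Their contribution is
computed in Section \ref{s4}, for $d$ up to any fixed power of $M$. In
Section \ref{s5}, quasimodularity and Markov's inequality for polynomials
carry the result to all larger $d$ and identify the constant term. The
argument does not use \eqref{CMSZ}, and gives another proof of it.

\subsection{Example: genus two}

For $g=2$, Corollary \ref{cor} holds with the error
$O(\sigma_{-1}(d)/d)$, as we show in Section \ref{end}. The extra
factor is needed. Indeed, the known formula (cf.\ \cite{EMS})
$\CC_d(3)=\frac38\big(\sigma_3(d)-(2d-1)\sigma_1(d)\big)$ gives
$$
\frac{\CC_d(3)}{2|C_1|}=\frac9{16}\left(\sigma_{-3}(d)
+\frac{3\sigma_{-3}(d)-2\sigma_{-1}(d)}{d}\right)
+O\Big(\frac{\log d}{d^2}\Big)\,.
$$

\subsection{Some open problems}

Our count does not distinguish the connected components of a stratum. It
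would be interesting to refine Theorem \ref{main} by the parity of the spin
structure, and to find its analog for quadratic differentials.

\section{A formula for connected coverings}\label{s2}

We write $(x)_k=x(x-1)\cdots(x-k+1)$ and
$$
R_d=\frac{\CC_d(C)}{2\prod|C_i|}\,,\qquad D=\prod_i(d)_{M_i}\,,\qquad
h=\frac Md\,,\qquad L=\log d\,.
$$
The letter $K$ denotes constants that may change from line to line.

\subsection{Fillings}

Fix a set $\Omega=\Omega_1\sqcup\dots\sqcup\Omega_s$ with
$|\Omega_i|=M_i$, and a permutation $\pi$ of $\Omega$ whose cycle type
$\mu^i$ on $\Omega_i$ is the nontrivial part of $C_i$. By a diagram we
mean a finite list of left-justified rows of boxes, in any order. Its
shape is the partition $\la$ formed by the row lengths.

\begin{definition}
A \emph{filling} is a map $f$ from $\Omega$ to the boxes of a diagram
which is injective on each $\Omega_i$. Let $f^*(a)$ be the position in the
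row of $f(\pi a)$ and the column of $f(a)$. The filling is
\emph{admissible} if $f^*(\Omega_i)=f(\Omega_i)$ for all $i$.
\end{definition}

A diagram with $d$ boxes has $D$ fillings. A filling is admissible if and
only if $\pi=\xi\eta$, where $\xi$ and $\eta$ preserve each $\Omega_i$,
every cycle of $\xi$ is placed in one row, and every cycle of $\eta$ in one
column. This factorization is unique, because $f^*=f\circ\eta$. Put
$u=|\xi|$ and $v=|\eta|$, where $|\cdot|$ is the length with respect to
transpositions. Then
\begin{equation}\label{uv}
u+v\ge M-n\ge M/2\,,\qquad u\equiv v\pmod 2\,.
\end{equation}

Consider the normalized characters
$\Ch_\mu(\la)=(|\la|)_{|\mu|}\,\chi^\la(\mu,1,\dots,1)/\dim\la$, which
are taken to be zero if $|\la|<|\mu|$. The formula of F\'eray and
\'Sniady \cite[\S2.1]{FS}, applied to each $\Omega_i$, states that
\begin{equation}\label{FS}
\prod_i\Ch_{\mu^i}(\la)=\sum_{\text{admissible fillings of }\la}(-1)^v\,.
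\end{equation}

\subsection{Stacks and configurations}

\begin{definition}
A \emph{stack} is a sequence of $r$ rectangles, the $j$th having $k_j$
rows of length $N_j$, regarded as one diagram. Its weight is
$1/(r!\,k_1\cdots k_r)$. Given a filling, join two rectangles if some
cycle of $\pi$ visits both. A \emph{configuration} is a stack of area $d$
with an admissible filling for which this graph is connected. The weight
of a configuration is the weight of its stack divided by $D$.
\end{definition}

The stacks of a given shape have total weight $1$, because
\begin{equation}\label{one}
\exp\sum_{N,k\ge1}\frac{z_N^k}{k}=\prod_N\frac1{1-z_N}\,.
\end{equation}
For a related use of the multiplicities of parts in computing connected
averages, see \cite{vI}. Let $W_{u,v}$ be the total weight of the
configurations with given $u$ and $v$.

\begin{theorem}\label{exact}
We have $W_{u,v}=W_{v,u}$ and
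$$
R_d=\sum_{v<u}(-1)^v\,W_{u,v}+\frac12\sum_v(-1)^v\,W_{v,v}\,.
$$
\end{theorem}

\begin{proof}
Attach to the $j$th cycle of $\pi$ a variable $t_j$ with $t_j^2=0$, and set
$$
Z(y_1,y_2)=\sum_{J\subset\{1,\dots,n\}}t^J\sum_\la q^{|\la|}
\sum_f y_1^u\,y_2^v\,,
$$
where $f$ runs over the admissible fillings of $\la$ by the cycles in $J$.
By \eqref{one}, we may sum over weighted stacks instead of partitions.
The position $f^*(a)$ is in a row of the same connected component as
$f(a)$. Hence a filled stack is admissible if and only if all its
components are, and $u,v$ are additive over components. The exponential
formula gives
$$
[t_1\cdots t_n\,q^d]\,\log Z=D\sum W_{u,v}\,y_1^uy_2^v\,.
$$
Transposing $\la$ and passing to $\pi^{-1}=\eta^{-1}\xi^{-1}$, which has
the same cycle types as $\pi$, shows that $Z(y_1,y_2)=Z(y_2,y_1)$. So
$W_{u,v}=W_{v,u}$.

By \eqref{FS} and Burnside's formula \cite[\S2.3]{EO}, the coefficient of
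$t^Jq^d$ in $Z(1,-1)$ counts possibly disconnected coverings together with
an identification of the nontrivial cycles of their monodromy with the
cycles in $J$. The logarithm counts the connected ones. Each covering has
$D/\prod|C_i|$ such identifications, so
\begin{equation}\label{logZ}
[t_1\cdots t_n\,q^d]\,\log Z(1,-1)=2DR_d\,.
\end{equation}
Thus $2R_d=\sum(-1)^vW_{u,v}$, and the symmetry and \eqref{uv} finish the
proof.
\end{proof}

\begin{example}
For $d=4$ and one $3$-cycle, the shapes $(4)$, $(3,1)$, $(2,2)$,
$(2,1,1)$, $(1^4)$ contribute $1$, $-\frac14$, $-\frac12$, $\frac18$,
$\frac34$ to $\sum(-1)^vW_{u,v}$. The sum is $\frac98$, in agreement with
$\CC_4(3)=9$ and $|C_1|=8$.
\end{example}

\section{Reduction to diagrams with one long row}\label{s3}

In this section $d$ is larger than an absolute constant, and $c$ denotes
positive absolute constants. We choose a longest row in each diagram and
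call it the first row. Let $e=d-\la_1$ be the number of boxes outside it,
and $\ell$ the number of elements of $\Omega$ placed outside it. Put
$$
E=L^8/h\,.
$$

\begin{proposition}\label{loc}
The configurations with $v\le u$ for which $e>E$ or $\ell>L^9$ have total
weight $O(d^{-3})$.
\end{proposition}

The proof rests on two estimates. One uses admissibility and the other
uses connectedness.

\subsection{The probability of being admissible}

We shall use Hoeffding's comparison \cite[Theorem 4]{H}: if $t$ boxes are
drawn without replacement and $Y$ of them fall in a set of density $p$,
then
\begin{equation}\label{Hoef}
\Ex\,z^Y\le\exp\big((z-1)pt\big)\,,\qquad z>0\,.
\end{equation}
Note also that $\Omega_i$ contains at least $M_i/3$ disjoint pairs
$(a,\pi a)$. The next lemma is an analog of Roichman's character bound
\cite{R} for the sum \eqref{FS} taken without signs.

\begin{lemma}\label{prob}
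A uniformly random filling of a diagram of shape $\la$ is admissible with
$v\le u$ with probability at most $\exp(-c\,he)$.
\end{lemma}

\begin{proof}
The restrictions of $f$ to the sets $\Omega_i$ are independent.

\emph{Case 1: $\la_1\ge7d/8$.} Take $t$ disjoint pairs $(a,\pi a)$ in
$\Omega_i$, with $M_i/3\le t\le d/2$, and reveal the boxes $f(\pi a)$.
Suppose $Y$ of them are outside the first row. For each of those,
admissibility forces $f(a)$ into a column of height at least $2$. Such
columns contain at most $2e\le d/4$ boxes, so this has conditional
probability at most $2^{-Y}$. By \eqref{Hoef},
$\Ex\,2^{-Y}\le\exp(-M_ie/6d)$. Now multiply over $i$.

\emph{Case 2: $\la'_1\ge7d/8$.} A cycle of $\xi$ has at most one element
in the first column. So at least $u$ elements lie outside that column, and
$u\ge M/4$ by \eqref{uv}. By \eqref{Hoef} with $z=2$, the probability is
at most $2^{-M/4}\exp(M/8)\le\exp(-cM)$.

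\emph{Case 3: $\la_1,\la'_1<7d/8$.} Let
$X=\sum_i|f(\Omega_i)\setminus f^*(\Omega_i)|$, so that $f$ is admissible
exactly when $X=0$. Composing one $f|_{\Omega_i}$ with a transposition of
boxes changes $X$ by at most $6$. Revealing the values of $f$ one at a
time, we get from Azuma's inequality
$\mathbb P(X=0)\le\exp(-(\Ex X)^2/72M)$. It suffices to show
$\Ex X\ge cM$.

Call $a\in\Omega_i$ bad if $f^*(a)\notin f(\Omega_i)$, or if
$f^*(a)=f^*(b)$ for another $b\in\Omega_i$. Then $X$ is at least half
the number of bad elements. We show that each $a$ is bad with probability
at least $c$.

The boxes $f(a)$ and $f(\pi a)$ are in different rows and different
columns with probability at least $1/5$. Indeed, this probability is at
least $1/3$ if $\la_1,\la_1'\le d/3$. It is always at least
$2(\la_1-1)(d-\la_1)/d^2$, and likewise for $\la_1'$.

Next, $f^*(a)$ equals a given position $(p,q)$ with probability at most
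$\la_p\la'_q/(d)_2$. So it is a box of $\la$ with $\la_p\la'_q\le d/10$
with probability at most $1/9$. We may therefore condition on values
$f(a),f(\pi a)$ in different rows and columns such that
$y=f^*(a)=(p,q)$ either is outside $\la$ or satisfies
$\la_p\la'_q>d/10$.

If $y$ is outside $\la$, then $a$ is bad. If $M_i\le d/2$, then
$y\notin f(\Omega_i)$ with probability at least $1/2$. In the remaining
case choose disjoint sets $U_1$ in column $q$ and $U_2$ in row $p$,
avoiding $f(a)$ and $f(\pi a)$, with
$|U_1||U_2|\ge\la_p\la_q'/4\ge d/40$. Take at least $d/6-2$ disjoint pairs
$(b,\pi b)$ in $\Omega_i\setminus\{a,\pi a\}$, and let $Y$ count those
with $f(b)\in U_1$ and $f(\pi b)\in U_2$. Then $\Ex Y\ge c$ and
$\Ex\,Y(Y-1)\le2(\Ex Y)^2$. By the Cauchy--Schwarz inequality,
$\mathbb P(Y>0)\ge\Ex Y/(1+2\Ex Y)$. If $Y>0$ then some $f^*(b)$ equals
$y$, and $a$ is bad.
\end{proof}

\subsection{The cost of connecting many rectangles}

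\begin{lemma}\label{tree}
If $h\le1/2$, the configurations with given $e$ and given $r\ge2$ have
total weight at most $\big(KL(1+he/r)^2\big)^r/r!$.
\end{lemma}

\begin{proof}
At the cost of a factor $r$, assume that the first row is in rectangle
$1$. The other rectangles have total area at most $e$, and they determine
rectangle $1$.

By connectedness we can reach the other rectangles one after another.
That is, for each $j\ge2$ there is $a_j\in\Omega$ such that $f(\pi a_j)$ is
in rectangle $j$ and $f(a_j)$ is in a rectangle reached earlier. Put
$b_j=\eta a_j$. The box $f(b_j)$ is in the row of $f(\pi a_j)$ and the
column of $f(a_j)$. The sets $\{b_j,\pi a_j\}$ are disjoint; call their
elements special.

The filling is determined by the following data: the pairs $(a_j,b_j)$;
the row of each $f(b_j)$ in its rectangle; the column of $f(\pi a_j)$ when
$\pi a_j\ne b_j$; and the values of $f$ on non-special elements. Indeed,
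the columns of the boxes $f(b_j)$ are then recovered in the order in which
the rectangles were reached.

If there are $t$ special elements, the others can be placed in at most
$(2/d)^tD$ ways, since $M\le d/2$. So the proportion of fillings that give
configurations is at most $\prod_{j\ge2}k_j(2h+4h^2N_j)$. The two terms
correspond to $b_j=\pi a_j$ and $b_j\ne\pi a_j$. For any $z>0$, the total
weight is therefore at most
$$
\frac{\exp(ze)}{(r-1)!}\Big(\sum_{k\le d}\sum_{N\ge1}(2h+4h^2N)
\exp(-zkN)\Big)^{r-1}
\le\frac{\exp(ze)}{(r-1)!}\Big(\frac{KLh}z+\frac{Kh^2}{z^2}\Big)^{r-1}.
$$
Take $z=r/e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{loc}]
There are at most $d^2$ pairs $(e,r)$. Suppose $h\le1/2$. There are at
most $d^{2r}$ stacks with $r$ rectangles, so by Lemma \ref{prob} we may
discard the pairs with $he\ge rL^2$. By Lemma \ref{tree}, a remaining pair
with $r\ge L^6$ has weight at most $(KL^5/r)^r\le\exp(-L^6)$, and we
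discard it too.

Suppose $h>1/2$. There are at most $\exp(K\sqrt e)$ shapes with given
$e$, so by Lemma \ref{prob} and \eqref{one} we may discard $he\ge L^2$.
The remaining stacks have $r\le e+1\le2L^2+1$.

In both cases we are left with $r<L^6$ and $he<L^8$. There are at most
$\exp(KL^7)$ such stacks. For each of them, \eqref{Hoef} shows that
$\ell>L^9$ has probability at most $2^{-L^9}\exp(L^8)$.
\end{proof}

\section{Coverings of moderate degree}\label{s4}

In this section $A$ is a fixed positive integer, on which constants may
depend.

\begin{theorem}\label{mid}
For each ramification type there is a number
$\rho=1-\zeta(2)/M+O(M^{-2})$, independent of $d$, such that
$$
R_d=\rho+\frac\theta d+O\left(\frac{\log^Kg_*}{g_*\,d}\right)
\qquad\text{for } \max M_i\le d\le M^A\,.
$$
\end{theorem}

\begin{lemma}\label{ltheta}
We have $\theta=O(1)$ and $\theta=\frac12+O(h)$.
\end{lemma}

\begin{proof}
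For $h\ge1/2$ this is clear, since $P_1\le1$ and $P_0\le\exp(-h)$. For
$h<1/2$ put $t=-\log P_0$. Then
$$
t=h+\tfrac12\textstyle\sum x_i^2+O(h^3)\,,\qquad
P_1/P_0=h+\sum x_i^2+O(h^3)\,.
$$
Substitute these in the classical expansion
$\sum\sigma_1(e)\exp(-te)=\zeta(2)/t^2-1/2t+O(1)$.
\end{proof}

As $R_d$ is at most the number of partitions of $d$, Theorem \ref{mid}
is trivial for bounded $d$. So assume that $d$ is large. Then
$M\ge d^{1/A}$ exceeds any fixed power of $L$.

In a configuration with $e\le E$ and $\ell\le L^9$, the first row is
longer than $d/2$ and so is a rectangle by itself. Also $v\le2\ell$, so
$v<u$ by \eqref{uv}. Let $T_\ell$ be the sum of the weights, with sign
$(-1)^v$, of the configurations with given $\ell$ and $e\le E$.
Connectedness gives $T_0=1$. By Theorem \ref{exact} and Proposition
\ref{loc},
\begin{equation}\label{RT}
R_d=1+\sum_{1\le\ell\le L^9}T_\ell+O(d^{-3})\,.
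\end{equation}

\subsection{Patterns}

Let $S\subset\Omega$ be the set of the $\ell\ge1$ elements outside the
first row, and put
$$
S'=\pi^{-1}(S)\setminus S\,,\qquad \alpha=|S'|\,,\qquad
\omega=\ell+\alpha\,.
$$
A subscript $i$ on $\ell,\alpha,\omega$ refers to the part inside
$\Omega_i$.

\begin{definition}
The \emph{pattern} of a filled stack consists of the set $S$, the
partition of $S\cup S'$ by columns, the partition of $S$ by rows, and the
coarser partition of $S$ by rectangles. The parts of the last partition
are called \emph{blocks}.
\end{definition}

In a configuration, each rectangle other than the first row contains a
block. Outside $S\cup S'$ we have $f^*=f$. Hence injectivity on each
$(S\cup S')\cap\Omega_i$, admissibility, connectedness and the sign
$(-1)^v$ can all be read from the pattern. We consider only patterns with
these three properties; they form a set that does not depend on $d$. In
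such a pattern $1\le\alpha\le\ell$, and every column meets $S$.

The set $S$ is made of $\alpha$ proper arcs of cycles of $\pi$ and at most
$(\ell-1)/2$ whole cycles. Each piece is specified by a first element and
a length. So there are at most
$(2\ell)^{K\ell}M^{\alpha+\lfloor(\ell-1)/2\rfloor}$ patterns $\fp$ with
given $\ell$ and $\alpha$, and
\begin{equation}\label{count}
\sum_{\fp:\ |S|=\ell}M^{-\omega}\le(2\ell)^{K\ell}\,
M^{-1-\lfloor\ell/2\rfloor}\,.
\end{equation}

The configurations with pattern $\fp$ and given $e$ have total weight
$w_\fp(e)\,\phi_\fp(e)$, where
$$
w_\fp(e)=\sum_{\sum k_BN_B=e}I(N)\prod_B\frac{(k_B)_{r_B}}{k_B}\,,\qquad
\phi_\fp(e)=\prod_i\frac{(d-e-\alpha_i)_{M_i-\omega_i}}{(d)_{M_i}}\,.
$$
Here $B$ runs over the blocks, $k_B\times N_B$ is the rectangle containing
$B$, and $r_B$ is the number of rows of the pattern in $B$. The number
$I(N)$ counts the ways to give the columns $c$ of the pattern distinct
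positions $j_c\le\min_{B\sim c}N_B$, where $B\sim c$ means that $B$ meets
$c$. The factor $\phi_\fp$ accounts for the remaining elements, which go
into the first row. The $r!$ orderings of the rectangles cancel the
factor $1/r!$.

\begin{lemma}\label{lattice}
For $y\ge1$ we have $\sum_{e\le y}w_\fp(e)\le y^\omega(1+\log y)^\ell$.
Moreover, there is a constant $\gamma_\fp=O_\ell(1)$ such that
$$
\sum_{e\le y}w_\fp(e)=\gamma_\fp\,y^\omega
+O_\ell\big(y^{\omega-1}(1+\log y)^\ell\big)\,.
$$
\end{lemma}

\begin{proof}
Let the pattern have $t\le\ell$ blocks and $b$ columns. Form a bipartite
multigraph $\Gamma$ with the blocks and the first row on one side, the
columns on the other, and one edge for each element of $S\cup S'$. If $a$
and $\pi a$ are in different rectangles, the edges $a$ and $\eta a$ join
these rectangles through a column. So $\Gamma$ is connected, and its
first Betti number is $\beta=\omega-t-b$.

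Fix the $k_B$ and put $\kappa=\max k_B$. We claim that
\begin{equation}\label{betti}
\prod_Bk_B^{\deg B-1}\Big/\prod_c\max_{B\sim c}k_B\le\kappa^{\beta-1}\,.
\end{equation}
For $1\le z<\kappa$, let $\Gamma_z$ be the subgraph formed by the edges at
the blocks with $k_B>z$. It is nonempty, so its Euler characteristic
satisfies $-\chi(\Gamma_z)\le\beta-1$. The logarithm of the left side of
\eqref{betti} equals $-\int_1^\kappa\chi(\Gamma_z)\,dz/z$, which proves the
claim.

We have $r_B\le\deg B$, $N_B\le y/k_B$, and
$I(N)\le\prod_c\min_{B\sim c}N_B$. By \eqref{betti}, the terms with given
$k_B$ contribute at most
\begin{equation}\label{fixedk}
\frac{y^\omega}{\kappa\prod k_B}\,\Big(\frac\kappa y\Big)^\beta\,,
\end{equation}
and they contribute nothing if $\kappa>y$. Summing over the $k_B$ proves
the first assertion. If $\beta\ge1$, it also proves the second, with
$\gamma_\fp=0$.

Let $\beta=0$. We may replace $I(N)$ by $\prod_c\min_{B\sim c}N_B$: the
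extra terms correspond to graphs in which two columns are merged, and
\eqref{fixedk} applies to them with $\beta=1$. The new summand is monotone
and homogeneous in $N$. Including the factor that depends on the $k_B$,
its integral over $\{N_B>0,\ \sum k_BN_B\le y\}$ has the form
$\gamma_ky^\omega$, where $\gamma_k\le1/(\kappa\prod k_B)$ by
\eqref{betti}. By monotonicity, the sum over lattice points lies between
$\gamma_k(y-t\kappa)_+^\omega$ and $\gamma_k(y+t\kappa)^\omega$. For
$\kappa\le y$ it thus differs from the integral by
$O_\ell(y^{\omega-1}/\prod k_B)$. Finally,
$\sum_{\kappa>y}\gamma_k=O_\ell((1+\log y)^\ell/y)$, so we can take
$\gamma_\fp=\sum_k\gamma_k$.
\end{proof}

\subsection{The terms with $\ell\ge2$}

Define
$$
\rho_2=\sum_{\fp:\ 2\le\ell\le12A}(-1)^v\,\gamma_\fp\Big/\binom M\omega\,.
$$
This does not depend on $d$, and $\rho_2=O(M^{-2})$ by \eqref{count}.

\begin{lemma}\label{T2}
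We have $\sum_{2\le\ell\le L^9}T_\ell=\rho_2+O(L^K/Md+d^{-3})$.
\end{lemma}

\begin{proof}
If $w_\fp(e)\ne0$ then $e\ge\ell_i$ for all $i$, whence
$\phi_\fp(e)\le\prod1/(d)_{\omega_i}\le(2/d)^\omega$. Since $E/d=L^8/M$,
Lemma \ref{lattice} and \eqref{count} give
$$
|T_\ell|\le L^{K\ell}\,M^{-1-\lfloor\ell/2\rfloor}\le M^{-\ell/4}\,.
$$
So the terms with $\ell>12A$ add up to $O(d^{-3})$. If $h>L^{-10}$, the
other terms and $\rho_2$ are $O(L^K/M^2)=O(L^{K+10}/Md)$, and we are done.

Let $h\le L^{-10}$, $\ell\le12A$ and $e\le E$. Then
\begin{align*}
\phi_\fp(e)&=\prod_i\frac1{(d-M_i+\omega_i)_{\omega_i}}
\prod_{0\le t<M_i-\omega_i}\Big(1-\frac{e+\alpha_i}{d-t}\Big)\\
&=d^{-\omega}(1-e/d)^{M-\omega}\big(1+O(hL^8)\big)\,.
\end{align*}
The function $(1-y/d)^{M-\omega}$ decreases from $1$, and is at most
$\exp(-L^8/2)$ for $E\le y\le d$. Partial summation and Lemma
\ref{lattice} give
$$
\sum_{e\le E}w_\fp(e)\phi_\fp(e)
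=\gamma_\fp\int_0^1\omega\,y^{\omega-1}(1-y)^{M-\omega}\,dy
+O(L^KhM^{-\omega})\,.
$$
The integral equals $1/\binom M\omega$. By \eqref{count}, the errors add
up to $O(L^Kh/M^2)=O(L^K/Md)$.
\end{proof}

\subsection{The term with $\ell=1$}

\begin{lemma}\label{T1}
We have $T_1=-\dfrac{\zeta(2)}{M-1}+\dfrac\theta d
+O\Big(\dfrac{L^K}{g_*d}\Big)$.
\end{lemma}

\begin{proof}
There are $M$ patterns: $S=\{a\}$, with $\pi^{-1}a$ in the column of $a$.
Each has $v=1$ and $w_\fp(e)=\sigma_1(e)$, so that
$\gamma_\fp=\zeta(2)/2$. Adding their factors $\phi_\fp$, we get
$T_1=-\sum_{e\le E}\sigma_1(e)\phi(e)$, where
$$
\phi(e)=\frac1{(d-e+1)(d-e)}\sum_iM_i\prod_j\ \prod_{0\le t<e-\delta_{ij}}
\Big(1-\frac{M_j}{d-t}\Big)\,.
$$
Replacing each of $d-t$, $d-e$, $d-e+1$ by $d$ turns this into
$\phi_0(e)=P_1P_0^{e-1}/d$. Since $\phi_0(e)\le3h\exp(-he)/d$, definition
\eqref{theta} gives
$$
-\sum_{e\le E}\sigma_1(e)\phi_0(e)=\frac\theta d-\frac{\zeta(2)}M
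+O(d^{-3})\,.
$$
It remains to show that
\begin{equation}\label{diff}
\sum_{e\le E}\sigma_1(e)\big(\phi(e)-\phi_0(e)\big)
=\frac{\zeta(2)}{M(M-1)}+O\Big(\frac{L^K}{g_*d}\Big)\,.
\end{equation}

Suppose $h>L^{-10}$. Then $e\le L^{18}$ and $he\le L^8$. The factors
$1-M_j/(d-t)$ have modulus at most $1$, so
$\phi-\phi_0=O((he+h^2e^2)/d^2)$. Thus the sum and the main term in
\eqref{diff} are both $O(L^K/d^2)$.

Suppose $h\le L^{-10}$. We have
$$
\log\frac{1-M_j/(d-t)}{1-x_j}=-M_j\Big(\frac1{d-t}-\frac1d\Big)
\big(1+O(h)\big)\,.
$$
Sum over $j$ and $t$, and compare the sum over $t$ with an integral. This
gives $\phi=\phi_0\,G\,(1+O(L^{16}/d))$, where
$$
G=\exp(he)(1-e/d)^{M-2}=1+O(L^{16}/M)\,.
$$
Also $\phi_0=(h/d)\exp(-he)(1+O(hL^8))$. Therefore
$$
\phi(e)-\phi_0(e)=\frac hd\Big(\psi(e)+O(L^K/d)\Big)\,,\qquad
\psi(y)=(1-y/d)^{M-2}-\exp(-hy)\,.
$$
Here $\psi(0)=0$ and $\psi'=O(hL^{16}/M)$ on $[0,E]$, so the variation of
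$\psi$ on this interval is $O(L^K/M)$. By partial summation, the sum in
\eqref{diff} equals
$$
\zeta(2)\,\frac hd\int_0^Ey\,\psi(y)\,dy+O\Big(\frac{L^K}{Md}\Big)
=\zeta(2)\Big(\frac1{M-1}-\frac1M\Big)+O\Big(\frac{L^K}{Md}\Big)\,,
$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mid}]
Put $\rho=1-\zeta(2)/(M-1)+\rho_2$, and combine \eqref{RT} with Lemmas
\ref{T2} and \ref{T1}. Since $d\le M^A$, we have $L=O(\log g_*)$.
\end{proof}

\section{Coverings of large degree}\label{s5}

\subsection{Quasimodularity with uniform constants}

Put $a_d=2DR_d/d^M$, so that $0\le a_d\le2R_d$. We need the following
quantitative form of quasimodularity.

\begin{proposition}\label{qm}
With absolute constants,
$$
a_d=\sum_{j,k}\alpha_{j,k}\,d^{-j}\sigma_{1-k}(d)
+O\big(M^{KM}d^{-M/4}\big)\,,
$$
where $k$ is even, $2\le k\le2g$, and $g-k/2\le j\le M$. The coefficients
depend only on the ramification type, and
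$$
\sum|\alpha_{j,k}|\le M^{KM}\,,\qquad \alpha_{0,2g}=2V(m)/\zeta(2g)\,.
$$
The error term is absent if $M<8$.
\end{proposition}

The functions $\Ch_\mu$ belong to the polynomial algebra $\Lambda^*$
generated by
$$
p_k=\bar p_k+(1-2^{-k})\zeta(-k)\,,\qquad
\bar p_k(\la)=\sum_{i\ge1}\big[(\la_i-i+\tfrac12)^k-(-i+\tfrac12)^k\big]\,.
$$
It is graded by giving $p_k$ weight $k+1$. Let $\langle\,\cdot\,\rangle_q$
be the average over partitions with respect to $q^{|\la|}$, and
$\langle\,\cdot\,|\dots|\,\cdot\,\rangle_q$ the joint cumulant. We use the
following result of \cite{BO} and \cite[\S\S4.2, 5.1]{EO}. If
$F_1,\dots,F_p$ are homogeneous of total weight $w$, then
$\langle F_1|\dots|F_p\rangle_q$ is a polynomial of weight $w$ in the
Eisenstein series $E_2,E_4,E_6$, and
\begin{equation}\label{drop}
\langle F_1|\dots|F_p\rangle_{\exp(-t)}=O(t^{-w+p-1})\,,\qquad t\to+0\,.
\end{equation}

Let $F(q)=[t_1\cdots t_n]\log Z(1,-1)$. By \eqref{logZ}, its coefficients
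are $d^Ma_d$.

\begin{lemma}\label{growth}
The series $F$ is a sum of quasimodular forms $F^{(w)}$ of weights
$w\le M+n$. For $q=\exp(-t)$ and $t\to+0$, we have
$F^{(w)}=O(t^{-w/2-g})$ and $F\sim2V(m)\,M!\,t^{-M-1}$.
\end{lemma}

\begin{proof}
For sets $J$ of cycles lying in one $\Omega_i$, define
$\varkappa_J\in\Lambda^*$ by
$$
\sum_Jt^J\Ch_{m_J}=\exp\sum_{J\ne\emptyset}t^J\varkappa_J\,,
\qquad m_J=(m_j)_{j\in J}\,.
$$
By a theorem of Do{\l}\c{e}ga, F\'eray and \'Sniady \cite[\S1]{DFS},
$\varkappa_J$ is a polynomial in the free cumulants of $\la$, and the
degree of each monomial is the total number of cycles of the two factors
in some transitive factorization of $\pi$ restricted to these cycles. The
$k$th free cumulant has degree $k$ and weight $k$ \cite[\S10]{IO}. So the
Riemann--Hurwitz formula shows that $\varkappa_J$ has weight at most
$\sum_{j\in J}m_j-|J|+2$.

Now $F=\sum\langle\varkappa_{J_1}|\dots|\varkappa_{J_p}\rangle_q$, where
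the sum is over the partitions of $\{1,\dots,n\}$ into such sets. A term
has components of weight $w\le2g-2+2p\le M+n$. For them the exponent in
\eqref{drop} satisfies $w-p+1\le w/2+g$. It can reach $M+1$ only if $p=n$.
The term with $p=n$ is $m_1\cdots m_n\sum_d\CC_d(m)q^d$, whose asymptotics
is given by \eqref{EO}.
\end{proof}

By the \emph{height} of a polynomial in the $p_k$, or in $E_2,E_4,E_6$, we
mean the sum of the absolute values of its coefficients.

\begin{lemma}\label{height}
The height of $F$ is $M^{O(M)}$.
\end{lemma}

\begin{proof}
Frobenius' formula \cite[\S3]{IO} reads
$$
\Ch_k=-\frac1k\,[z^{-1}]\;(z-\tfrac12)_k\,
\exp\sum_{j=1}^k\frac{\bar p_j}j\big(z^{-j}-(z-k)^{-j}\big)\,,
$$
where the expansion is at $z=\infty$. Apply Cauchy's estimate on $|z|=3k$,
$|\bar p_j|=1$, and use $|p_j-\bar p_j|\le j^j$. This shows that $\Ch_k$
has height $M^{O(k)}$ for $k\le M$.

Now multiply cycles of lengths $\mu_j$, and sort the terms according to
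the coincidences between their entries. We find that
$\prod\Ch_{\mu_j}-\Ch_\mu$ is a sum of functions $\Ch_\nu$ with
$|\nu|<|\mu|$, where parts equal to $1$ are allowed. At most $|\mu|^{2t}$
of them have $|\nu|=|\mu|-t$. By induction, $\Ch_\mu$ has height
$M^{O(|\mu|)}$ and weight at most $2|\mu|$ whenever $|\mu|\le M$.
Expanding the logarithm in the definition of $F$ costs a factor
$n^{O(n)}$. So it suffices to show that for a monomial $p_\nu$ of weight
$w\ge2$, the form $\langle p_\nu\rangle_q=P(E_2,E_4,E_6)$ has height
$w^{O(w)}$.

We have $|p_\nu(\la)|\le(|\la|+w)^w$. Hence
$|\langle p_\nu\rangle_q|\le w^{O(w)}$ whenever $q=\exp(2\pi i\tau)$ and
$1/\operatorname{Im}\tau=O(w)$. Let $|\tau-2i|\le1$, and apply this bound
at the images of $\tau$ under matrices in $SL(2,\mathbb Z)$ with bottom
row $(a,b)$, $1\le a,b\le K\sqrt w$. By the transformation laws of the
Eisenstein series,
$$
\big|P\big(X,E_4(\tau),E_6(\tau)\big)\big|\le w^{O(w)}\qquad\text{for}
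\quad X=E_2(\tau)+\frac6{\pi i}\,\frac a{a\tau+b}\,.
$$
For suitable $K$ there are more than $w$ such points $X$. They are bounded
and their mutual distances are at least $w^{-O(1)}$. Lagrange
interpolation extends the bound to all $|X|\le1$. Since $P$ is homogeneous
and $E_4^3/E_6^2$ is not constant, the bound then holds on a fixed
polydisc in $\mathbb C^3$. Cauchy's estimate completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{qm}]
Let $\cD=q\,d/dq$ and $\delta=12\,\partial/\partial E_2$. The commutator
$[\delta,\cD]$ is multiplication by the weight. For even $w\ge2$ we have
$$
F^{(w)}=\sum_{0\le i<w/2}\cD^if_i\,,
$$
where $f_i$ is modular of weight $k=w-2i$, or is a multiple of $E_2$ if
$k=2$; see \cite[\S5.3]{Z}. The operator $\cD\delta$ acts on the summands
by the distinct integers $i(w-i-1)$, and $\delta^i\cD^if_i$ is a positive
integer multiple of $f_i$. Both $\cD$ and $\delta$ multiply heights by
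$O(w)$. Writing the projections onto the summands as polynomials in
$\cD\delta$, we see from Lemma \ref{height} that $f_i$ has height
$M^{O(M)}$.

Write $f_i$ as a multiple of
$G_k=\frac12\zeta(1-k)+\sum\sigma_{k-1}(d)q^d$ plus a cusp form $f$. The
numbers $|\zeta(1-k)|$ are bounded below, so the multiplier is
$M^{O(M)}$. Hence $|f|\le M^{O(M)}|q|$ on the fundamental domain, and
$(\operatorname{Im}\tau)^{k/2}|f|\le M^{O(M)}$ everywhere. By Hecke's
estimate, the $d$th coefficient of $\cD^if$ is at most $M^{O(M)}d^{w/2}$.
Since $w\le3M/2$, this gives the error term. If $M<8$ then $w<12$, and
there are no cusp forms.

For $q=\exp(-t)$ and $t\to+0$ we have
$\cD^iG_k\sim\zeta(k)(k+i-1)!\,t^{-(w+k)/2}$, while the cusp terms tend to
zero. By Lemma \ref{growth}, only $k\le2g$ can occur. The $d$th
coefficient of $\cD^iG_k$ is $d^{M-j}\sigma_{1-k}(d)$, where
$$
j=M+1-(w+k)/2\ge g-k/2\,.
$$
The last assertion of Lemma \ref{growth} gives the value of
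$\alpha_{0,2g}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}

There are finitely many ramification types with bounded $M$. For each of
them, Proposition \ref{qm} gives
$$
R_d=V(m)\frac{\sigma_{1-2g}(d)}{\zeta(2g)}
+O\Big(\frac{\sigma_{3-2g}(d)}d\Big)\,.
$$
This proves the theorem for bounded $M$, and also the statement about
$g=2$ in the introduction. From now on $M$ is large. Set
$$
Q_c(x)=\sum_{j,k}\alpha_{j,k}\,c^{1-k}x^j\,,\qquad c=1,2,\dots\,.
$$
These polynomials have degree at most $M$, and the main term in
Proposition \ref{qm} is $\sum_{c\mid d}Q_c(1/d)$. Let $Y=M^B$, where
$B\ge7$ is an absolute integer so large that
$M^{KM}Y^{3-M/4}\le M^{-M}$, with $K$ as in that proposition. For
$d\ge Y$ the error term there is $O(d^{-3})$. We shall use Theorem
\ref{mid} with $A=15B$.

\emph{Large divisors.} We have $j+k-1\ge g>M/4$ in every term. Hence
$|Q_c(0)|$, $|Q_c'(0)|$ and, for $c\le d$,
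$$
d^2\,\big|Q_c(1/d)-Q_c(0)-Q_c'(0)/d\big|
$$
are at most $M^{KM}c^{2-g}$. The sum of this bound over $c>Y$ is
$O(M^{-M})$.

\emph{Small divisors.} Let $c\le Y$ and $Q=\sum_{c'\mid c}Q_{c'}$. For a
prime $p$ with $Y<p\le8M^2Y$, Theorem \ref{mid} gives $a_{cp}=O(1)$, and
therefore $Q(1/p)=O(1)$. The gap after a large prime $p$ is at most
$p^{2/3}$ \cite{I}. So every point of $[0,1/Y]$ is within $1/(4M^2Y)$ of
one of these points $1/p$. In the supremum norm on $[0,1/Y]$, Markov's
inequality says that $\|Q'\|\le2M^2Y\|Q\|$. Thus
$\|Q\|\le O(1)+\frac12\|Q\|$, that is, $\|Q\|=O(1)$.

Taking $c=1$ shows that $V(m)=O(1)$. By M\"obius inversion, $Q_c=O(Y)$ on
$[0,Y^{-2}]$ for all $c\le Y$. By Markov's inequality again,
$Q_c'=O(Y^4)$ and $Q_c''=O(Y^6)$ on that interval.

Now expand each $Q_c(1/d)$ to first order, and multiply $a_d$ by
$$
\frac{d^M}{2D}=\frac12+\frac1{2d}\sum_i\binom{M_i}2+O(M^4/d^2)\,.
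$$
For all $d\ge Y^2$ we obtain
\begin{equation}\label{large}
R_d=V(m)\frac{\sigma_{1-2g}(d)}{\zeta(2g)}+\frac1d\sum_{c\mid d}b_c
+O\Big(\frac{Y^7}{d^2}\Big)\,,
\end{equation}
where the $b_c$ do not depend on $d$, $\sum|b_c|=O(Y^5)$, and
$\sum_{c>Y}|b_c|=O(M^{2-M})$. Only $k=2g$ and $k=2g-2$ occur with $j\le1$.
So $b_c$ is a linear combination of $c^{1-2g}$ and $c^{3-2g}$, which
means that
\begin{equation}\label{bc}
b_c=c^{1-2g}\Big(\frac{4-c^2}3\,b_1+\frac{c^2-1}3\,2^{2g-1}b_2\Big)\,.
\end{equation}

\emph{Matching the two ranges.} Put $\epsilon=\log^KM/M$, with $K$ from
Theorem \ref{mid}. Recall that $\theta=\frac12+O(M/d)$, and note that
$\sigma_{1-2g}(d)/\zeta(2g)=1+O(4^{-g})$. Comparing \eqref{large} with
Theorem \ref{mid}, we get
$$
d\,\big(V(m)-\rho\big)+\sum_{c\mid d}b_c=\tfrac12+O(\epsilon)\,,\qquad
Y^8\le d\le Y^{15}\,.
$$
The choice $d=Y^{15}$ gives $V(m)-\rho=O(Y^{-10})$. This proves
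\eqref{CMSZ}, and it turns Theorem \ref{mid} into Theorem \ref{main} for
all $d\le Y^8$.

Next take $d=p$ and $d=2p$, for a prime $p$ between $Y^8$ and $2Y^8$. We
find $b_1=\frac12+O(\epsilon)$ and $b_2=O(\epsilon)$. By \eqref{bc},
$\sum_{c\ge2}|b_c|=O(\epsilon)$. Hence
$\sum_{c\mid d}b_c=\theta+O(\epsilon)$ for all $d\ge Y^8$, and in this
range Theorem \ref{main} follows from \eqref{large}. \qed

\end{document}
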